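\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\J}{\mathcal J}
\newcommand{\G}{\mathcal G}
\newcommand{\dist}{\operatorname{dist}}

\title[Rings maximize the first Robin eigenvalue]{Rings maximize the first Robin eigenvalue\\ for a strongly attractive boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Among all bounded Lipschitz domains of the plane with given area, we look for those which \emph{maximize} the first eigenvalue of the Laplacian with an attractive Robin condition. Antunes, Freitas and Krej\v{c}i\v{r}\'ik conjectured that, once the disk ceases to be optimal, the solution is a ring. We prove this for every sufficiently strong attraction: a maximizer exists, and every maximizer is bounded by two concentric circles. No restriction is placed on the number or the shape of the holes. We also find the asymptotic behavior of the maximum and of the optimal rings.

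The proof uses parallel sets issued from each component of the boundary. On the outer component they are tilted by a weight, which comes from an inequality for closed curves.
\end{abstract}

\maketitle

\paragraph{\small\textbf{Key words.} Robin Eigenvalue, Shape Optimization, Parallel Sets.}

\paragraph{\small\textbf{AMS subject classifications.} 35P15, 49Q10, 52A40.}

\section{Introduction}

In many optimization problems for a first eigenvalue the solution is a disk, and it is found by symmetrization. When the disk is not optimal, identifying the solution is usually much harder.

A classical example is the Laplacian on a bounded Lipschitz domain $\Om\subset\R^2$ with the attractive Robin condition $\partial_\nu u=\beta u$, $\beta>0$. Its first eigenvalue is
\[
\la_1(\Om,\beta):=\min_{\substack{u\in H^1(\Om)\\ u\neq0}}\frac{\int_\Om|\nabla u|^2\,dx-\beta\int_{\partial\Om}u^2\,ds}{\int_\Om u^2\,dx}.
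\]
In 1977 Bareket \cite{bar} conjectured that the disk maximizes $\la_1$ among domains of given area. In 2015 Freitas and Krej\v{c}i\v{r}\'ik \cite{fk} proved this for small $\beta$, and showed that for large $\beta$ the disk is beaten by a \emph{ring}, that is, a domain bounded by two concentric circles. On the basis of numerical computations, Antunes, Freitas and Krej\v{c}i\v{r}\'ik \cite{afk} then conjectured that beyond a critical value of $\beta$ the maximizer is a ring (a spherical shell in higher dimension), whose radii grow with $\beta$.

For the Dirichlet condition, the extremality of rings goes back to Payne and Weinberger \cite{pw} and Hersch \cite{her}. They use parallel sets issued from the two boundary curves, whose lengths must satisfy the matching condition $L_0^2-L_1^2=4\pi|\Om|$. Henrot and Zucco \cite{hz} controlled the parallel sets of an arbitrary continuum by its outer Minkowski content. They also showed that the isoperimetric defect of a hole violates the matching condition in a harmless direction, and deduced that the best obstacle in a disk is a concentric disk. We carry these two ideas over to the Robin problem.

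There are two obstructions. The Robin eigenvalue is not monotone with respect to inclusion. More seriously, the outer boundary is now free, and its isoperimetric defect acts in the \emph{unfavorable} direction. We deal with both through the following quantity.

\begin{definition}[Layer content]
Let $\alpha\in(0,1)$ and let $D\subset\R^2$ be a Lipschitz open set with compact boundary. We set
\[
\J_D(u):=\alpha\int_{\partial D}u^2\,ds-\int_D\big(|\nabla u|^2+u^2-1\big)\,dx .
\]
The \emph{layer content} $\G(D)$ is the supremum of $\J_D(u)$ among Lipschitz functions $u\ge1$ which equal $1$ outside a bounded set.
\end{definition}

To place our result we distinguish three problems, according to the constraint and to the size of $\beta$. The paper is devoted to the third one.

\subsection*{Problem 1: maximizing the eigenvalue with given perimeter}
Here the disk is optimal for every $\beta$, see \cite{afk}. In higher dimension the ball is optimal among convex sets \cite{bfnt} and, by a recent result of Zhao \cite{zhao}, among all Lipschitz sets.

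\subsection*{Problem 2: maximizing the eigenvalue with given area and moderate attraction}
The weak attraction result of \cite{fk} was extended to convex sets of any dimension in \cite{gkp}. In the plane, Dai, Sun and Zhang \cite{dsz} recently found the exact range of optimality of the disk, by a computer-assisted proof. For area $\pi$, the disk is the only maximizer when $\beta<\beta_c\approx4.1115$, it ties with one ring at $\beta_c$, and it is beaten by that ring when $\beta>\beta_c$.

\subsection*{Problem 3: maximizing the eigenvalue with given area and strong attraction}
For $A>0$ and large $\beta$ we study
\begin{equation}\label{problem}
\max\{\la_1(\Om,\beta):\ \Om\subset\R^2\text{ bounded Lipschitz domain},\ |\Om|=A\}.
\end{equation}
To our knowledge, the solution has not been identified for any value of $\beta$ beyond the threshold of \cite{dsz}, and existence is known there only for a relaxed problem \cite{bc}. The expansion $\la_1=-\beta^2-\beta\max_{\partial\Om}\kappa+o(\beta)$, where $\kappa$ is the curvature (see \cite{pp}), holds for a fixed smooth domain. It does not decide the question, since good competitors become large and thin as $\beta$ grows.

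We prove that \emph{there is an absolute constant $\beta_0$ such that, for $\beta\sqrt A\ge\beta_0$, problem \eqref{problem} has a solution and every solution is a ring} (Theorem~\ref{main}). This settles the optimality of rings conjectured in \cite{afk}, in the plane and for strong attraction. Our constant $\beta_0$ is not explicit. We do not treat the bounded range of parameters between it and the threshold of \cite{dsz}, the monotonicity of the radii, or higher dimensions.

In Section~\ref{sec.2} we collect the geometric tools. In Section~\ref{sec.3} we estimate the layer content of the holes and of the region enclosed by the outer boundary. The second estimate is the core of the paper. In Section~\ref{sec.4} we identify the optimal domains, first among perforated disks and then in general. Test functions constrained by $u\ge1$ and a signed area estimate also appear in \cite{dsz}, where the latter is applied to level curves of $|\nabla\log u|$. Here a signed area estimate is used by duality, to select a weight along the boundary.

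\section{Parallel sets and an inequality for closed curves}\label{sec.2}

We write $|E|$ for the area and $P(E)$ for the perimeter of a set $E$, and we identify $\R^2$ with $\mathbb C$. A Jordan curve $\gamma$ is parametrized counterclockwise by arc length. Its outer normal is $e^{i\theta}$, so that $\gamma'=ie^{i\theta}$, $\kappa=\theta'$ and $\int\kappa\,ds=2\pi$. We use the following known facts; see \cite[Lemma~2.2]{hz} for (i) and \cite{nagy} for (ii).

\begin{theorem}[Parallel sets]\label{nagy}
\ \begin{itemize}
\item[(i)] Let $K$ be a continuum, and let $m(t)$ be the area of the set of points outside $K$ at distance at most $t$ from $K$. Then the outer Minkowski content $\ell=\lim_{t\to0}m(t)/t$ exists, and $m(t)\le\ell t+\pi t^2$.
\item[(ii)] Let $M$ be a bounded open set with connected complement, and let $m(t)$ be the area of the set of points of $M$ at distance at most $t$ from $\partial M$. Then $m(t)+\pi t^2$ is concave between $0$ and the inradius of $M$. Hence, if $\lim_{t\to0}m(t)/t\le\ell$, then $m'(t)\le(\ell-2\pi t)_+$ for a.e.\ $t>0$.
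\end{itemize}
For Lipschitz sets both limits are equal to the perimeter.
\end{theorem}

By the Pestov--Ionin theorem \cite{pi}, a Jordan curve enclosing an area less than $\pi$ has curvature larger than $1$ somewhere. We need a version in which the excess of curvature is detected by a slowly varying weight. Throughout the paper
\[
\epsilon:=10^{-3},\qquad \Lambda:=1.01 .
\]

\begin{lemma}\label{weight}
There are absolute constants $c_0,C>0$ with the following property. Let $\gamma$ be a $C^{1,1}$ Jordan curve of length $\ell\le4.04\,\pi$, enclosing an area $\mathsf A\le\pi$, with $\kappa\le K$ for some $K\ge1$. Then there is a function $\zeta\in W^{2,\infty}(\gamma)$ such that
\begin{equation}\label{zeta}
|\zeta|\le\tfrac34,\qquad|\zeta'|\le C\sqrt K,\qquad\zeta''\le C(1+\kappa_-),
\end{equation}
and
\begin{equation}\label{gain}
\int_\gamma\big[\zeta(\kappa-1)-\epsilon\zeta^2-\epsilon\zeta'^2\big]ds\ \ge\ (\ell-2\pi)_++c_0\big[(\ell-2\pi)^2+(\pi-\mathsf A)^2\big].
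\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta$ maximize the left-hand side of \eqref{gain} among $H^1$ functions with $|\zeta|\le3/4$, and let $S\ge0$ be the maximum. This is a one-dimensional obstacle problem with bounded data, so $\zeta\in W^{2,\infty}$. Put
\[
\chi:=2\epsilon\zeta',\qquad p:=\kappa-1+\chi' .
\]
The optimality condition says that, for a.e.\ $s$, the number $\zeta(s)$ maximizes $zp(s)-\epsilon z^2$ over $|z|\le3/4$. Thus $2\epsilon\zeta''=2\epsilon\zeta+1-\kappa$ where $|\zeta|<3/4$, while $\zeta''=0$ a.e.\ elsewhere. This gives the last bound in \eqref{zeta} and also $\zeta''\ge-CK$. Since $\zeta$ is bounded and periodic, the bound on $\zeta'$ follows.

Set $N:=\int(|p|+|\chi|)\,ds$ and $B:=\frac12\int\chi^2ds$. An integration by parts gives
\[
S=\int\Big[\zeta p-\epsilon\zeta^2+\frac{\chi^2}{4\epsilon}\Big]ds .
\]
For $0\le\tau\le3/4$ we have $\zeta p-\epsilon\zeta^2\ge\tau|p|-\epsilon\tau^2$ and $\chi^2/(8\epsilon)\ge\tau|\chi|-2\epsilon\tau^2$. Therefore
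\begin{equation}\label{dual}
S\ge\tau N+2B-3\epsilon\tau^2\ell .
\end{equation}

Now consider the closed curve $\sigma:=\gamma-e^{i(\theta+\chi)}$. Since $(\theta+\chi)'=1+p$, we have $|\sigma'|\le|\chi|+|p|$, so $\sigma$ has length at most $N$. Its signed area is $\mathsf A-\int\cos\chi\,ds+\pi$. The isoperimetric inequality for closed curves bounds this area from below by $-N^2/(4\pi)$, whence
\begin{equation}\label{steiner}
\ell-\pi-\mathsf A\le B+\frac{N^2}{4\pi}.
\end{equation}

Let $d_0:=2.04\,\pi$ and $d:=\min\{\ell-\pi-\mathsf A,\,d_0\}$. We claim that
\begin{equation}\label{104}
S\ge1.04\,d .
\end{equation}
If $d\le B$, take $\tau=0$ in \eqref{dual}. Otherwise \eqref{steiner} gives $N\ge\sqrt{4\pi(d-B)}\ge\sqrt{4\pi/d}\,(d-B)$. We take $\tau=\frac34\sqrt{d/d_0}$. Since $\frac34\sqrt{4\pi/d_0}>1.05$, we obtain $S\ge1.05(d-B)+2B-4\epsilon d$, and \eqref{104} follows.

If $\ell\ge2\pi$, then $d\ge\ell-2\pi$ and $d\ge\pi-\mathsf A$. Both quantities are bounded, so \eqref{104} implies \eqref{gain}. If $\ell<2\pi$, the constant competitor $(2\pi-\ell)/10$ gives $S\ge(2\pi-\ell)^2/20$, while \eqref{104} gives $\pi-\mathsf A\le S+(2\pi-\ell)$. Again \eqref{gain} follows.
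\end{proof}

The upper bound on the curvature will come from a classical auxiliary problem, familiar from the theory of Cheeger sets.

\begin{lemma}\label{round}
Let $O$ be a smooth Jordan domain with $P(O)<\Lambda|O|$, and let $L$ minimize $P(L)-\Lambda|L|$ among subsets of $O$. Then the following properties hold.
\begin{itemize}
\item[(i)] Up to a null set, $L$ is a non empty finite union of $C^{1,1}$ Jordan domains with disjoint closures. Each of them has $\kappa\le\Lambda$ and perimeter at least $2\pi$.
\item[(ii)] The set $\partial L\cap O$ consists of circular arcs with endpoints on $\partial O$, none of which exceeds a half circle.
\item[(iii)] Suppose that $L$ is connected, and let $T$ be the part of $O\setminus\overline L$ cut off by one such arc $\Gamma$. For every Lipschitz function $f\ge0$ on $\overline T$,
\[
\int_{\partial T\cap\partial O}f\,ds-\int_\Gamma f\,ds\ge\int_T(\Lambda f-|\nabla f|)\,dx .
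\]
\end{itemize}
\end{lemma}

\begin{proof}
A minimizer exists, and it is non empty because $O$ has negative energy. Since $O$ is smooth, $P(E\cap O)\le P(E)+C_O|E\setminus O|$ for every bounded set $E$. Hence $P(L)\le P(E)+C_O'|E\triangle L|$ for every such $E$. By the regularity theory for these almost minimizers \cite[Part~III]{mag}, $\partial L$ is a finite union of disjoint $C^1$ Jordan curves with bounded curvature.

Filling a hole of $L$ would lower the energy, and inward variations give $\kappa\le\Lambda$. Each component $L'$ has non positive energy, so $P(L')\le\Lambda|L'|\le\Lambda P(L')^2/(4\pi)$. This gives $P(L')\ge4\pi/\Lambda$ and proves (i).

Inside $O$ the first variation gives $\kappa=\Lambda$. A full circle is excluded by the last bound on $P(L')$. The second variation along an arc is $\int(v'^2-\Lambda^2v^2)\,ds$, so its length is at most $\pi/\Lambda$. This proves (ii).

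For (iii), compare $L$ with $L\cup(T\cap\{f>\eta\})$, integrate over $\eta>0$ and use the coarea formula.
\end{proof}

\section{Boundary layers: radial profiles, holes and outer boundary}\label{sec.3}

In this section $\alpha\in(0,1)$ is fixed, and
\[
R:=\frac1{1-\alpha^2},\qquad w:=\operatorname{artanh}\alpha=\tfrac12\log R+O(1).
\]

We start with the radial problem. For $c\ge0$, let $U=U_c$ solve $U''+U'/t=U$ with $U(c)=1$ and $U'(c)=0$. The function $y=y_c:=U'/U$ satisfies
\begin{equation}\label{riccati}
y'=1-y^2-\frac yt,\qquad y''=-\Big(2y+\frac1t\Big)y'+\frac y{t^2}.
\end{equation}
Hence $y'>0$ for $t>c$, and $y$ increases from $0$ to $1$. Let $r(c)>c$ be the point where $y=\alpha$. If $c>0$, then $y$ decreases as $t$ decreases from $c$, and it reaches $-\alpha$ at a point $a(c)>0$, because $(ty)'=t(1-y^2)$. We put $a(0):=0$.

The function $U_c(|x|)$ is a positive eigenfunction of $\mathcal R_c:=\{a(c)<|x|<r(c)\}$, which we understand as a disk when $c=0$. So $\la_1(\mathcal R_c,\alpha)=-1$. The maps $r$ and $a$ are continuous, strictly increasing and unbounded, and we may define
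\[
G(r(c)):=\pi\big(r(c)^2-c^2\big),\quad H(a(c)):=\pi\big(c^2-a(c)^2\big),\quad A_*:=\min_{c\ge0}|\mathcal R_c| .
\]
Thus $G$ and $H$ are the areas of the outer and inner layers of $\mathcal R_c$. The minimum is attained, and it depends continuously on $\alpha$, thanks to the lower bound on $G$ below.

For $t\ge c$ we also introduce
\[
E(t):=\int_c^t(U'^2+U^2-1),\qquad W(t):=\int_c^tE,\qquad F(t):=\alpha U(t)^2-E(t),
\]
and we extend $E$ and $W$ by zero for $t<c$. Differentiation shows that
\begin{equation}\label{E}
E=t\,(U^2-U'^2-1)=UU'+\int_c^t\Big(\frac{UU'}s-1\Big)ds,\qquad F'=2UU'(\alpha-y)-\frac Et .
\end{equation}

\begin{lemma}\label{radial}
Let $c>0$, $r=r(c)$ and $a=a(c)$. Then the following properties hold.
\begin{itemize}
\item[(i)] $r>\alpha R$, $\ c-a\le w\le r-c$, and $G(r)\ge2\pi rw$. This also holds for $c=0$.
\item[(ii)] $G(r)=2\pi\big(rF(r)+W(r)\big)$ and $G'(r)=2\pi F(r)=2\pi r\big(1-U(r)^2y'(r)\big)$.
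\item[(iii)] $H(a)$ is strictly increasing and $H(a)/a^2$ is strictly decreasing.
\end{itemize}
\end{lemma}

\begin{proof}
The first inequality in (i) is $y'(r)>0$. The next two follow by comparing \eqref{riccati} with $y'=1-y^2$. For the last one, $\Phi=ty$ satisfies $\Phi'\le t(1-\Phi^2/r^2)$ on $(c,r)$, so that $\int_c^rt\,dt\ge rw$.

For (ii), the equation of $U$ gives $\int_c^rtE'\,dt=r\alpha U(r)^2-G(r)/(2\pi)$, and the left-hand side equals $rE(r)-W(r)$. Linearizing \eqref{riccati} we find $\partial_cy=-c/(tU^2)$, so $r'(c)=c/\big(rU(r)^2y'(r)\big)$. This gives $G'(r)=2\pi r(1-U^2y')$, which equals $2\pi F(r)$ by \eqref{E}.

For (iii), the function $\eta=-y$ decreases from $\alpha$ to $0$ on $[a,c]$. In the variables $V=(t^2-a^2)/2$ and $s=t/a$ it solves, respectively,
\[
\frac{d\eta}{dV}=-\frac{1-\eta^2}{\sqrt{a^2+2V}}-\frac\eta{a^2+2V},\qquad\frac{d\eta}{ds}=-a(1-\eta^2)-\frac\eta s .
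\]
By comparison, when $a$ grows the zero of $\eta$ moves to a larger $V$ and to a smaller $s$.
\end{proof}

Functions of the distance to the boundary give the first bounds on the layer content.

\begin{lemma}\label{parallel}
Let $D$ be a Lipschitz Jordan domain with $P(D)=2\pi b$. Then
\begin{equation}\label{hole}
\G(\R^2\setminus\overline D)\ge H(b).
\end{equation}
Moreover, let $\delta:=\dist(\cdot,\partial D)$. Then
\begin{equation}\label{strip}
\J_D\big(\cosh(w-\delta)_+\big)\ge wP(D),
\end{equation}
and, for every $c>0$ and $t>c$,
\begin{equation}\label{const}
\J_D\big(U_c(\max\{t-\delta,c\})\big)\ge2\pi\big[bF(t)+W(t)-W(t-b)\big].
\end{equation}
\end{lemma}

\begin{proof}
For \eqref{hole}, choose $c$ with $a(c)=b$ and take $u=U_c(\min\{b+\delta,c\})$. The density $|\nabla u|^2+u^2-1$ is a non negative, non increasing function of $\delta$. By Theorem~\ref{nagy}(i) its integral is at most
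\[
2\pi\int_b^c(U'^2+U^2-1)\,t\,dt=2\pi b\,\alpha U(b)^2-H(b).
\]
The other two inequalities follow from Theorem~\ref{nagy}(ii). It bounds the bulk integrals by $P(D)(\sinh w\cosh w-w)$ and by $2\pi\int_0^bE'(t-s)(b-s)\,ds$, respectively.
\end{proof}

In the rest of this section $\alpha$ is close to $1$. The symbols $o(\cdot)$ and $O(\cdot)$ refer to $\alpha\to1$, and they are uniform with respect to all the other data. Let $r_*$ be a minimum point of $G$. We call a radius $\varrho$ \emph{relevant} if
\[
r(0)<\varrho\le r_*,\qquad G(\varrho)\le A_*,\qquad G'(\varrho)\le0 .
\]

\begin{lemma}\label{asym}
We have $r_*=(1+o(1))R$ and
\begin{equation}\label{Astar}
A_*\le2G(r_*)-2\pi w^2\le(4\pi+o(1))Rw<G(r(0)).
\end{equation}
In particular $r_*$ is relevant. Let $\varrho=r(c)$ be relevant, and put $W_0:=W(\varrho)$ and $F_0:=F(\varrho)$. Then $\varrho=(1+o(1))R$, $\varrho-c\le5w$ and $-W_0\le\varrho F_0\le0$. Moreover, for $|t-\varrho|\le1$,
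\begin{equation}\label{EW}
W=\tfrac12U^2\big(1+O(w^2/R)\big),\quad\frac EW=2+o(1),\quad\Big|\frac{F'}E+\frac1\varrho\Big|\le o(1/R)\,|t-\varrho| .
\end{equation}
\end{lemma}

\begin{proof}
For fixed $\eta>0$ and $c=(1+\eta)R$, equation \eqref{riccati} gives
\[
r(c)-c\le\int_0^\alpha\frac{dy}{1-1/c-y^2}=w+O_\eta(1).
\]
Hence $G(r_*)\le(2\pi+o(1))Rw$, and Lemma~\ref{radial}(i) gives $r_*=(1+o(1))R$. By the same lemma, the inner layer of the ring with outer radius $r_*$ has area at most $2\pi(r_*-w)w\le G(r_*)-2\pi w^2$. Also $G(r(0))>\pi\alpha^2R^2$. This proves \eqref{Astar}.

Let $\varrho$ be relevant. Then $\alpha R<\varrho\le r_*$ and $\varrho-c\le G(\varrho)/(\pi\varrho)\le5w$. The bounds on $F_0$ follow from Lemma~\ref{radial}(ii). Since $y'(\varrho)=1/R-\alpha/\varrho=o(1/R)$, the second equation in \eqref{riccati} gives $y'=o(1/R)$ for $|t-\varrho|\le1$.

The condition $G'(\varrho)\le0$ means $U(\varrho)^2\ge1/y'(\varrho)$, so $U^2\ge R$ on this interval. The second formula for $E$ in \eqref{E} now yields
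\[
E=U^2\big(y+O(1/R)\big)+O(w),\qquad W=\tfrac12U^2\big(1+O(w/R)\big)+O(w^2).
\]
These are the first two estimates in \eqref{EW}. The third follows from the formula for $F'$ in \eqref{E}, because $|y-\alpha|\le o(1/R)|t-\varrho|$.
\end{proof}

When $F_0<0$, the bound \eqref{const} with $t=\varrho$ gets worse as the perimeter grows. This is the unfavorable isoperimetric defect mentioned in the introduction. The next theorem shows that it is always compensated.

\begin{theorem}\label{outer}
There is $\alpha_0<1$ such that the following holds for $\alpha\in[\alpha_0,1)$. Let $\varrho$ be relevant and let $O$ be a Lipschitz Jordan domain with $|O|\le\pi\varrho^2$ and $\G(O)\le G(\varrho)$. Then $O$ is a disk of radius $\varrho$.
\end{theorem}

\begin{proof}
We first consider a \emph{smooth} Jordan domain $O$ with $|O|\le\pi\varrho^2$ and $P(O)<\Lambda|O|$. Let $L\subset O$ be given by Lemma~\ref{round}, and put $\ell:=P(L)/\varrho$ and $\mathsf A:=|L|/\varrho^2\le\pi$. We construct $u\ge1$, with $u$ and $|\nabla u|$ bounded in terms of $\alpha$ and $\varrho$ only, such that
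\begin{equation}\label{claim}
\J_O(u)\ge G(\varrho)+\min\Big\{1,\ c_0W_0\big[(\ell-2\pi)^2+(\pi-\mathsf A)^2\big]\Big\}.
\end{equation}
There are four cases. In the first three we define $u$ on $L$ with a constant boundary value, and extend it to $O$ by this constant. Since $P(O)-P(L)\ge\Lambda|O\setminus L|$ and $\alpha\Lambda>1$, we then have $\J_O(u)\ge\J_L(u)$.

\smallskip
\emph{Case 1: $\ell>4.04\,\pi$.} By \eqref{strip} and \eqref{Astar} we obtain $\J_L(u)\ge wP(L)\ge A_*+1\ge G(\varrho)+1$.

\smallskip
\emph{Case 2: $L$ is not connected.} In this case only, $U,W,F$ and $c$ refer to the radius $r_*$. Thus $F(r_*)=0$ and $G(r_*)=2\pi W(r_*)$. We show that each component $D$ of $L$ carries a function with boundary value $U(r_*)$ and $\J_D\ge G(r_*)$. By \eqref{Astar} this gives $\J_L(u)\ge A_*+1$.

Write $P(D)=2\pi b$, with $b\ge1$. If $b\ge r_*-c$, we use \eqref{const} with $t=r_*$. Otherwise $b\le5w$, and we take the profile of the disk,
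\[
u:=U(r_*)\,\frac{U_0\big(b-\dist(\cdot,\partial D)\big)}{U_0(b)} .
\]
By comparison in \eqref{riccati} we have $y_c(c+t)\ge y_0(t)$, so $U(r_*)\ge U_0(b)$ and $u\ge1$. Theorem~\ref{nagy}(ii) gives
\[
\J_D(u)\ge2\pi b\,\big(\alpha-y_0(b)\big)\,U(r_*)^2 .
\]
The function $1-1/(2t)$ is a strict supersolution of the first equation in \eqref{riccati}, and $y_0(1)<1/2$. So $y_0<1-1/(2t)$ for $t\ge1$. Moreover $y_0=I_1/I_0=1-\frac1{2t}-\frac1{8t^2}+O(t^{-3})$ as $t\to\infty$. Hence $t(1-y_0(t))\ge\frac12+c_1/t$ for $t\ge1$, with an absolute constant $c_1>0$. Since $1-\alpha\le1/R$, it follows that
\[
b\,(\alpha-y_0(b))\ge\frac12+\frac{c_1}{5w}-\frac{5w}R .
\]
By the first estimate in \eqref{EW}, we get $\J_D(u)\ge2\pi W(r_*)$ for $\alpha$ close to $1$.

\smallskip
\emph{Case 3: $L$ is connected and $P(L)\le2\pi w^2$.} We use \eqref{const} with $t=\varrho+1$. By Lemma~\ref{asym}, $F(t)=O(W_0/R)$ and $W(t)=(e^2+o(1))W_0$. Since $P(L)\ge2\pi$, we obtain $\J_L(u)\ge2\pi(e^2-1-o(1))W_0$. This exceeds $G(\varrho)+1$, because $2\pi W_0\ge G(\varrho)\ge1$.

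\smallskip
\emph{Case 4: $L$ is connected, $P(L)>2\pi w^2$ and $\ell\le4.04\,\pi$.} We apply Lemma~\ref{weight} to $\partial L/\varrho$, with $K=\Lambda\varrho$, and regard $\zeta$ as a function on $\partial L$. From now on $\gamma$, $s$, $\kappa$ and all derivatives refer to $\partial L$ itself. Define $\psi$ on $\partial L$ by
\[
W(\psi)=(1+\zeta)W_0 .
\]
Since $\frac14\le1+\zeta\le\frac74$ and $W'/W=2+o(1)$, we have $|\psi-\varrho|<1$ and
\[
\max\psi-\min\psi\le\tfrac12\log7+o(1)<0.98 .
\]
Moreover $\psi'=W_0\zeta'/E(\psi)$ and $\psi''\le W_0\zeta''/E(\psi)$. After rescaling, \eqref{zeta} gives $|\psi'|=O(R^{-1/2})$ and $\psi''\le O(1/R)(1+\kappa_-)$. Thus the angle $\phi:=\arcsin\psi'$ satisfies
\begin{equation}\label{phi}
\phi=o(1),\qquad\kappa+\phi'\le\Lambda+o(1).
\end{equation}

We introduce the tilted parallel curves
\[
X(s,t):=\gamma(s)-\big(\psi(s)-t\big)\,n(s),\qquad n:=e^{i(\theta+\phi)} .
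\]
A direct computation gives
\[
\partial_tX=n,\qquad\partial_sX=j\,in,\qquad j(s,t):=\cos\phi-(\psi-t)(\kappa+\phi').
\]
Let $t_0:=\max\psi-0.98$ and $Q:=\{(s,t):t_0\le t\le\psi(s)\}$. Since $0.98\,\Lambda<0.99$, \eqref{phi} gives $j\ge1/200$ in a neighborhood of $Q$. There $X$ is locally bi-Lipschitz, by the inverse function theorem for Lipschitz maps. Every point of $X(Q)$ has finitely many preimages in $Q$, and each of them determines a local branch $x\mapsto t(x)$ with $|\nabla t|=1$.

The open set $M:=L\setminus X(Q)$ has connected complement. Since $X(Q)$ contains a neighborhood of $\partial L$ in $\overline L$, the boundary of $M$ lies on the curve $X(\cdot,t_0)$. By looking at a nearest point of $\partial M$, we see that every $x\in M$ has the form $X(s,t_0-\delta(x))$, where $\delta:=\dist(\cdot,\R^2\setminus M)$. By the area formula, Theorem~\ref{nagy}(ii) applies to $M$ with the length
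\[
\ell_0:=\int j(s,t_0)\,ds\ge\frac{P(L)}{200}>2\pi(t_0-c).
\]
Here we used $P(L)>2\pi w^2$ and $t_0-c\le5w+1$. Notice also that
\begin{equation}\label{deep}
\ell_0-2\pi(t_0-t)=\int j(s,t)\,ds\qquad\text{for every }t .
\end{equation}

Next we extend $\psi$ to $O\setminus L$. By Lemma~\ref{round}(ii), on each arc of $\partial L\cap O$ the function $\psi$ is Lipschitz for the Euclidean distance, with constant $O(R^{-1/2})$. We extend it to the region $T$ cut off by this arc, with the same Lipschitz constant and the same range. Put
\[
v:=\begin{cases}U(\psi)&\text{in }O\setminus L,\\ U(\max\{t_0-\delta,c\})&\text{in }L,\end{cases}
\]
and let $u(x)$ be the largest among $v(x)$ and the values $U(t)$ with $(s,t)\in Q$ and $X(s,t)=x$.

The function $u$ is locally Lipschitz in $O$. Indeed, a branch can end only where $t=t_0$ or $t=\psi$. At points of the first kind $v\ge U(t_0)$, so no jump is created. Points of the second kind lie on $\partial L$, where the branch inside $L$ matches the value $U(\psi)$ of $v$ outside $L$. We also have $|\nabla u|\le u\le U(\varrho+1)$, and $u\ge U(\psi)$ on $\partial O$.

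At almost every point, the density $|\nabla u|^2+u^2-1$ is that of $v$ or that of one of the branches, and on $L\setminus M$ it is that of a branch. All these densities are non negative. We estimate the branches by the area formula, and the integral over $M$ by Theorem~\ref{nagy}(ii) and \eqref{deep}. Together they contribute at most
\begin{align*}
\int_{\partial L}\int_c^{\psi}E'(t)\,j(s,t)\,dt\,ds&=\int_{\partial L}\big[E(\psi)\cos\phi-W(\psi)(\kappa+\phi')\big]ds\\
&=\int_{\partial L}\big[E(\psi)(\cos\phi+\phi\sin\phi)-W(\psi)\kappa\big]ds\\
&\le\int_{\partial L}\big[E(\psi)(1+\psi'^2)-W(\psi)\kappa\big]ds .
\end{align*}
In $O\setminus L$ we have $|\nabla v|=o(1)\,v$. We apply Lemma~\ref{round}(iii) with $f=v^2$ and sum over the arcs. Since $\alpha\Lambda\to1.01$, this gives
\[
\alpha\int_{\partial O}U(\psi)^2ds-\alpha\int_{\partial L}U(\psi)^2ds\ge\int_{O\setminus L}\big(|\nabla v|^2+v^2\big)dx .
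\]
Altogether,
\begin{equation}\label{reduced}
\J_O(u)\ge\int_{\partial L}\big[F(\psi)+W(\psi)\kappa-E(\psi)\psi'^2\big]ds .
\end{equation}

It remains to compare \eqref{reduced} with \eqref{gain}. Since $dF/dW=F'/E$ and $|\psi-\varrho|=O(|\zeta|)$, the estimates \eqref{EW} yield, for $\alpha$ close to $1$,
\[
F(\psi)\ge F_0-\frac{W_0}\varrho\big(\zeta+\epsilon\zeta^2\big),\qquad E(\psi)\psi'^2=\frac{W_0^2\,\zeta'^2}{E(\psi)}\le\epsilon W_0\varrho\,\zeta'^2 .
\]
Let $S$ be the left-hand side of \eqref{gain} for the curve $\partial L/\varrho$. By Lemma~\ref{radial}(ii) and the bounds $-W_0\le\varrho F_0\le0$,
\begin{align*}
\J_O(u)\ge\varrho F_0\ell+2\pi W_0+W_0S&=G(\varrho)+\varrho F_0(\ell-2\pi)+W_0S\\
&\ge G(\varrho)+W_0\big(S-(\ell-2\pi)_+\big).
\end{align*}
Now \eqref{gain} gives \eqref{claim}.

\smallskip
Finally, let $O$ be as in the statement. Testing $\G(O)<\infty$ with large constants gives $\alpha P(O)\le|O|$, so $P(O)<\Lambda|O|$. We approximate $O$ from inside by smooth Jordan domains $O_k$ with uniform Lipschitz character, whose arc length measures converge weakly to that of $\partial O$ (see \cite[Theorem~1.12]{ver}). For large $k$ the construction above gives sets $L_k\subset O_k$ and functions $u_k$.

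The $u_k$ extend to equibounded, equi-Lipschitz functions $u_k\ge1$ on $\overline O$, so that $\J_{O_k}(u_k)-\J_O(u_k)\to0$ as $k\to\infty$. Since $\J_O(u_k)\le G(\varrho)$, inequality \eqref{claim} forces $|L_k|\to\pi\varrho^2$ and $P(L_k)\to2\pi\varrho$. Hence $|O|=\pi\varrho^2$ and $L_k\to O$ in measure. By lower semicontinuity $P(O)\le2\pi\varrho$, and $O$ is a disk of radius $\varrho$.
\end{proof}

\section{Optimal domains}\label{sec.4}

A bounded Lipschitz domain of the plane can be written as $\Om=O\setminus\bigcup_{i=1}^m\overline{D_i}$, with $m\ge0$. Here $O$ and the holes $D_i$ are Lipschitz Jordan domains, and the sets $\overline{D_i}\subset O$ are disjoint. We will use the scaling law $\la_1(k\Om,\beta/k)=k^{-2}\la_1(\Om,\beta)$.

\subsection{Perforated disks}

The next result replaces the theorem of Hersch, Payne and Weinberger. As in \cite{hz}, the isoperimetric inequality for the holes takes the place of the matching condition.

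\begin{proposition}\label{ring}
Let $\alpha\in(0,1)$, $c>0$ and $r=r(c)$. Assume that
\[
\la_1(\Om,\alpha)\ge-1,\qquad|\Om|\le|\mathcal R_c|,\qquad|O|\ge\pi r^2,\qquad\G(O)\ge G(r).
\]
Then $\Om$ is a translate of $\mathcal R_c$.
\end{proposition}

\begin{proof}
Let $u_0$ be a competitor for $\G(O)$, let $u_i$ be a competitor for $\G(\R^2\setminus\overline{D_i})$, and set $u:=\max_{i\ge0}u_i$ on $\Om$. The assumption $\la_1(\Om,\alpha)\ge-1$ gives $\J_\Om(u)\le|\Om|$. Since the bulk densities of the $u_i$ are non negative,
\begin{equation}\label{split}
|\Om|\ge\J_\Om(u)\ge\J_O(u_0)+\sum_{i\ge1}\J_{\R^2\setminus\overline{D_i}}(u_i).
\end{equation}

Write $P(D_i)=2\pi b_i$, $b:=(\sum b_i^2)^{1/2}$ and $a:=a(c)$. The isoperimetric inequality gives
\[
\pi(r^2-a^2)\ge|\Om|=|O|-\sum|D_i|\ge\pi(r^2-b^2),
\]
so $b\ge a>0$. By \eqref{split}, \eqref{hole} and Lemma~\ref{radial}(iii),
\[
|\Om|\ge G(r)+\sum H(b_i)\ge G(r)+H(b)\ge G(r)+H(a)=|\mathcal R_c| .
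\]
Thus equality holds in both chains. It follows that $O$ is a disk of radius $r$, which we center at the origin, and that there is exactly one hole, a disk of radius $a$ with center $x_1$.

Now take $u_0=U_c(\max\{|x|,c\})$ and $u_1=U_c(\min\{|x-x_1|,c\})$. The right-hand side of \eqref{split} equals $|\mathcal R_c|$. If $x_1\ne0$, the set $\{a<|x-x_1|<c,\ |x|>c\}$ has positive area. On this set the density of $u_1$ is positive, and each point either lies outside $\Om$ or also carries a positive density of $u_0$. The second inequality in \eqref{split} would then be strict, which is impossible. Hence $x_1=0$.
\end{proof}

\begin{corollary}
Let $\beta>0$. Among Lipschitz domains obtained from a given disk by removing finitely many holes of given total area, the ring is the only maximizer of $\la_1(\cdot,\beta)$.
\end{corollary}

\begin{proof}
Rescale so that the ring has eigenvalue $-1$, and call $\alpha$ the rescaled parameter. The radial eigenfunction has an interior minimum at some $c>0$, so $\alpha<1$ and the ring is $\mathcal R_c$. The function $u_0$ above shows that $\G(O)\ge G(r(c))$. Proposition~\ref{ring} then applies to every competitor with $\la_1\ge-1$.
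\end{proof}

\subsection{General domains}

We now combine Theorem~\ref{outer} and Proposition~\ref{ring}.

\begin{theorem}\label{main}
There is an absolute constant $\beta_0$ such that, whenever $\beta\sqrt A\ge\beta_0$, problem \eqref{problem} has a solution and every solution is a ring. Moreover, as $\beta^2A\to\infty$, the maximum equals
\[
-\beta^2-\big(2\pi+o(1)\big)\frac{\log(\beta^2A)}A ,
\]
and the outer radius and the width of any optimal ring are asymptotic to
\[
\frac{\beta A}{2\pi\log(\beta^2A)}\qquad\text{and}\qquad\frac{\log(\beta^2A)}\beta .
\]
\end{theorem}

\begin{proof}
The function $\alpha\mapsto\alpha^2A_*(\alpha)$ is continuous and tends to infinity as $\alpha\to1$. Hence, if $\beta^2A$ is large, there is $\alpha\in[\alpha_0,1)$ with $\alpha^2A_*=\beta^2A$. We rescale by $k:=\beta/\alpha$. The parameter becomes $\alpha$ and the prescribed area becomes $A_*$. By \eqref{Astar} there is $c>0$ with $|\mathcal R_c|=A_*$, and this ring has eigenvalue $-1$. It is therefore enough to prove that every $\Om$ with $|\Om|=A_*$ and $\la_1(\Om,\alpha)\ge-1$ is a translate of one of the rings $\mathcal R_c$.

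Inequality \eqref{split}, with $u_i=1$ for $i\ge1$, gives $\G(O)\le A_*$. We also have $\G(O)\ge G(r_*)$. If $|O|\le\pi r_*^2$, this follows from Theorem~\ref{outer}, since the disk of radius $r_*$ has layer content at least $G(r_*)$. If $|O|>\pi r_*^2$, then $P(O)>2\pi r_*$, and it follows from \eqref{const} with $t=r_*$, because $F(r_*)=0$.

By \eqref{Astar}, there is a smallest $\varrho\in(r(0),r_*]$ with $G(\varrho)=\G(O)$. It satisfies $G'(\varrho)\le0$, so it is relevant. Theorem~\ref{outer} then gives $|O|\ge\pi\varrho^2$. Write $\varrho=r(c)$. Since $|\Om|=A_*\le|\mathcal R_c|$, Proposition~\ref{ring} shows that $\Om$ is a translate of $\mathcal R_c$.

For the asymptotics, note that $\alpha\to1$ as $\beta^2A\to\infty$. By Lemmas~\ref{radial} and~\ref{asym}, both radii of $\mathcal R_c$ are asymptotic to $R$. We have $\varrho-c\ge w$ and, by \eqref{riccati},
\[
c-a(c)\ge\int_0^\alpha\frac{d\eta}{1+1/a(c)-\eta^2}=w-O(1).
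\]
Together with \eqref{Astar}, this shows that the width of $\mathcal R_c$ is asymptotic to $2w\sim\log R$, and that $\beta^2A\sim A_*\sim2\pi R\log R$. Hence $R\sim\beta^2A/\big(2\pi\log(\beta^2A)\big)$. In the original scale lengths are divided by $k\sim\beta$, and the maximum is $-k^2=-\beta^2-k^2/R$. The three formulas follow.
\end{proof}

\begin{remark}
Connectedness is not needed in \eqref{problem}. The proof also applies when $|\Om|\le A_*$, and it shows that every domain with $\la_1(\Om,\alpha)\ge-1$ has area at least $A_*$. If an open set satisfies $\la_1\ge-1$, so does each of its components. Hence a bounded Lipschitz open set of area $A_*$ with $\la_1\ge-1$ is connected.
\end{remark}

\end{document}
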